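# Quantum Geodesic Functions and Volumes of Convex Cores

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a volume conjecture for the geodesic functions of quantum Teichmüller theory. Two measured laminations that fill a punctured surface are approximated by large multicurves, and we take the constant term of the product of the two quantum geodesic functions. For real $q\to1$, this constant term grows exponentially, and the rate is the largest volume of an anti-de Sitter convex core with the prescribed bending laminations. This holds for every punctured surface, every filling pair and every approximation by even multicurves, with no bound on the bending. For $|q|=1$ and small bending along multicurves, the same constant term gives the hyperbolic volume of the quasi-Fuchsian convex core.

## 1 Introduction

The graph description of Teichmüller space turns the trace of a closed geodesic into a Laurent polynomial, and the quantization of [CF, Ka2] turns this polynomial into an element of a quantum torus. Chekhov and Penner [CP] asked how these quantum geodesic functions see Thurston's measured laminations, and Chekhov [Ch] raised the same question for bordered surfaces. The algebraic part of the theory is now well understood. The quantum functions exist for all multicurves [BW, AK], their coefficients are positive [CKKO], and so are their structure constants [MQ].

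Since Kashaev's volume conjecture [Ka1], one also expects the large-weight limit of such a theory to produce three-dimensional geometry. Conjectures of this kind have been made for state integrals [AnK], for intertwiners of mapping classes [BWY] and for polyhedra [CGV]. Proofs usually start from an explicit formula in a fixed number of quantum dilogarithms or $6j$-symbols, as in [BDKY]. Anti-de Sitter volumes have appeared in this way for a single tetrahedron [LMSWY]. A general measured lamination offers no such formula, because the multicurves approximating it have unbounded complexity.

This paper determines the limit for arbitrary laminations. We pair two multicurves by taking the constant term of the product of their quantum geodesic functions, and prove that
$$
h\log\langle\lambda_h,\mu_h\rangle_h\longrightarrow 2\,\mathrm{Vol},\qquad q=e^{h/2},\quad h\lambda_h\to\lambda,\quad h\mu_h\to\mu .
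$$
Here Vol is the largest volume of an anti-de Sitter convex core bent along $\lambda/2$ and $\mu/2$. Such convex cores were introduced by Mess [Me]. Over closed surfaces, their existence for prescribed bending is due to Bonsante and Schlenker [BSc], and their volumes were estimated in [BST].

In Section 2, we recall the quantum geodesic functions and state the two main results, Theorems 2.2 and 2.3.

Section 3 is geometric. We show that twice the volume of a convex core is the Hamiltonian action of a closed path made of two earthquakes.

In Section 4, we prove Theorem 2.2. We find the growth of the coefficients of one geodesic function by exponential tilting, as in the Cramér–Mogulskii theorem [DZ]. We then use quantum Whitehead moves to isolate the constant term.

In Section 5, we continue the result to $|q|=1$. The absence of zeros is proved by an induction of the kind used for partition functions by Heilmann–Lieb, Dobrushin and Barvinok (see [Ba]).

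The limits of these results are listed in the concluding section.

## 2 Graph description and quantum geodesic functions

### 2.1 Shear coordinates and earthquakes

Let $\Sigma$ be an oriented surface of finite type with at least one puncture and negative Euler characteristic, other than the thrice-punctured sphere. Fix an ideal triangulation $\Delta$, or equivalently its dual fat graph. Shear coordinates identify the Teichmüller space of cusped hyperbolic structures with the vector space
$$
V=\{x\in\mathbb R^\Delta:\ \text{the sum of the coordinates around each puncture is }0\}.
$$
The bracket $\{x_e,x_f\}=\varepsilon_{ef}$ is constant, and these sums generate its center [Ch]. Thus $\varepsilon$ is a symplectic form on $V^*$. We write $e\in V^*$ for the coordinate $x_e$, and $L\subset V^*$ for the lattice spanned by the edges. Define $J:V^*\to V$ and a symplectic form $\omega$ on $V$ by
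$$
\langle l,Jk\rangle=\varepsilon(k,l),\qquad \omega(Jk,z)=\langle k,z\rangle .
$$

Let $\mathcal{ML}$ be the space of compactly supported measured laminations, and put $H_\lambda=\ell_\lambda/2$, where $\ell_\lambda$ is the length. We use the following facts [Ke, Wo].

- $H_\lambda$ is analytic on $V$ and depends continuously on $\lambda$.
- The time-$t$ flow of $\dot z=J\,dH_\lambda(z)$ is the earthquake $E_{t\lambda}$. We orient $\Sigma$ so that it is a left earthquake.
- If $\lambda,\mu$ *fill*, that is, $i(\lambda,\nu)+i(\mu,\nu)>0$ for all $\nu\ne0$, then $H_\lambda+H_\mu$ is proper.

For a closed geodesic $\gamma$, the function $2\cosh(n\ell_\gamma/2)$ is a sum of exponentials of linear forms. Taking logarithms, dividing by $n$ and passing to limits shows that every $H_\lambda$ is convex and Lipschitz.

### 2.2 Quantum geodesic functions

In the quantum theory we use triangulations without self-folded triangles. We write $\mathbf e^k=e^{\langle k,x\rangle}$ for Weyl-ordered monomials, so that
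$$
\mathbf e^k*\mathbf e^l=q^{\varepsilon(k,l)}\mathbf e^{k+l},\qquad q=e^{h/2}.
$$
The coefficient of $\mathbf e^k$ in $F$ is denoted by $F[k]$. For real $h$, the notation $F\le F'$ means inequality of all coefficients.

Let $G_\gamma$ be the quantum geodesic function, or quantum trace, of a nonperipheral simple closed curve. For a multicurve $\sum n_i\gamma_i$ put
$$
\Theta=\prod_i T_{n_i}(G_{\gamma_i}),\qquad T_n(u+u^{-1})=u^n+u^{-n}.
$$
The coordinate vector $a$ of the multicurve consists of its intersection numbers with the edges, divided by two. We call the multicurve *even* if $a\in\mathbb Z^\Delta$. If peripheral curves with weights of either sign are allowed, every $a\in\mathbb Z^\Delta$ occurs exactly once [FG]. Peripheral curves contribute the factor $1$ on $V$. We thus obtain a function $\Theta_a$ for each $a\in\mathbb Z^\Delta$.

**Proposition 2.1** ([AK, CKKO, MQ]). *The $\Theta_a$ are the quantum theta functions. In particular, before restriction to $V$, they have the following properties.*

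1. *Their coefficients lie in $\mathbb Z_{\ge0}[q^{\pm1}]$ and are invariant under $q\mapsto q^{-1}$, in every chart obtained by mutations. The highest term is $\mathbf e^a$, and $q=1$ gives the classical function.*
2. *Their structure constants lie in $\mathbb Z_{\ge0}[q^{\pm1}]$.*

Comparing highest terms, we obtain for real $h$
$$
\Theta_a*\Theta_b\ \ge\ q^{\varepsilon(a,b)}\,\Theta_{a+b}. \tag{2.1}
$$

We also need the form of the quantum Whitehead move, or mutation, at an edge $e$. Group the terms $\mathbf e^k$ of $\Theta_a$ according to the value $\varepsilon(e,k)=\pm m$, with $m\geq0$. Up to a linear relabeling of exponents, the move multiplies or divides each group, according to the sign, by
$$
\prod_{i=1}^m\bigl(1+q^{2i-m-1}e^{x_e}\bigr)=\sum_{j=0}^m{m\brack j}e^{jx_e},\qquad
{m\brack j}=\prod_{i=1}^j\frac{\sinh (h(m-i+1)/2)}{\sinh (hi/2)} .
$$
The product here is the commutative one. Consequently, for one of the two signs of $\varepsilon(e,k)$,
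$$
\Theta_a[k]=\sum_{j=0}^m{m\brack j}\,c_{k-je},\qquad c_l\ge0, \tag{2.2}
$$
with the same numbers $c_l$ along the whole line $k+\mathbb Ze$. We then call $k$ *$e$-divisible*.

### 2.3 The pairing and convex cores

For even multicurves $\lambda,\mu$, we define
$$
\langle\lambda,\mu\rangle_h=(\Theta_\lambda*\Theta_\mu)[0]=\sum_{k\in L}\Theta_\lambda[k]\,\Theta_\mu[-k].
$$
A mutation only relabels the terms with $m=0$, so this Laurent polynomial in $q$ does not depend on $\Delta$.

Anti-de Sitter space is $PSL(2,\mathbb R)$ with its Lorentzian metric of curvature $-1$. Its boundary is $\mathbb{RP}^1\times\mathbb{RP}^1$. Two points $x,y\in V$ give two Fuchsian representations, conjugate by a homeomorphism of the circle. The *convex core* $C(x,y)$ is the convex hull of the graph of this homeomorphism, divided by $\pi_1\Sigma$. By Mess's theorem [Me] (see [BB, BSe] for general circle homeomorphisms), its two boundary components are bent along $\lambda/2$ and $\mu/2$, where
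$$
y=E_\lambda(x),\qquad x=E_\mu(y). \tag{2.3}
$$
Let $\mathcal F(\lambda,\mu)$ be the set of solutions $(x,y)$ of (2.3).

**Theorem 2.2.** *Let $\lambda,\mu\in\mathcal{ML}$ fill $\Sigma$. Let $h\to0^+$ along a sequence, and let $\lambda_h,\mu_h$ be even multicurves with $h\lambda_h\to\lambda$ and $h\mu_h\to\mu$. Then $\mathcal F(\lambda,\mu)$ is nonempty, and*
$$
\lim h\log\langle\lambda_h,\mu_h\rangle_h=2\max_{(x,y)\in\mathcal F(\lambda,\mu)}\operatorname{Vol}C(x,y).
$$

**Theorem 2.3.** *Let $\lambda,\mu$ be filling multicurves with even weights. There is $r>0$ such that $\langle N\lambda,N\mu\rangle_{s/N}\neq0$ for all complex $s$ with $|s|<r$ and all large $N$. The limit*
$$
F(s)=\lim_{N\to\infty}\frac1N\log\langle N\lambda,N\mu\rangle_{s/N}
$$
*exists and is holomorphic in this disc. For $0<\theta<r$,*
$$
F(i\theta)=\frac2\theta\operatorname{Vol}C_\theta ,
$$
*where $C_\theta$ is the convex core of a quasi-Fuchsian hyperbolic manifold with bending laminations $\theta\lambda/2$ and $\theta\mu/2$.*

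## 3 Earthquakes and anti-de Sitter geometry

Fix $x\in V$ and $\lambda\in\mathcal{ML}$. Put $z(t)=E_{t\lambda}(x)$ and $y=z(1)$. In this section $\Delta$ is any ideal triangulation. We compare a volume with the quantity
$$
U_\Delta=H_\lambda(x)-\frac12\int_0^1\omega(\dot z,z)\,dt-\frac12\,\omega(y,x).
$$
Since $H_\lambda$ is constant along the path, we can also write
$$
U_\Delta=\int_0^1\Bigl(H_\lambda(z)-\Bigl\langle dH_\lambda(z),\ \frac z2+\frac{x+y}4\Bigr\rangle\Bigr)dt. \tag{3.1}
$$

### 3.1 Pleated surfaces

Each lifted triangle of $\Delta$ spans a spacelike ideal triangle with vertices on the graph of the circle homeomorphism. These triangles form a locally spacelike pleated surface $P_\Delta$ in the convex hull. Its induced metric has shear coordinates $(x+y)/2$, so it is complete. Hence $P_\Delta$, like the two boundary components of the hull, is the graph of a $1$-Lipschitz function over the hemisphere in the conformal model [BSe].

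Let $W_\Delta$ be the volume, modulo $\pi_1\Sigma$, of the region between $P_\Delta$ and the boundary component bent along $\lambda/2$.

**Lemma 3.1.** *$C(x,y)$ has finite volume, and $W_\Delta$ is continuous in $\lambda$.*

*Proof.* Near a cusp, use the chart with metric $(du\,dv+d\rho^2)/\rho^2$, $\rho>0$. Place the cusp at infinity, with holonomy $(u,v)\mapsto(u+1,v+1)$, and let the boundary graph pass through $(0,0)$. The graph lies in the slab $|u-v|\le1$. So does the hull, since the walls of the slab are totally geodesic. Modulo the holonomy, the part of the hull with $\rho>\rho_0$ has volume $O(\rho_0^{-2})$.

Remove the regions $\rho>\rho_0+1$ from $P_\Delta$ at all cusps. What remains is the union of the translates of a compact set $K$. Each point of the hull lies on $P_\Delta$ or is timelike related to a point of $P_\Delta$. Two timelike related points of the slab have $|\Delta\rho|\le1$. The points of the hull that are timelike related to $K$ form a relatively compact set, because no point of the hull is causally related to a point of the graph.

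Thus the hull is covered by translates of one compact set and by the regions $\rho>\rho_0$, locally uniformly in $(x,y)$. This proves finiteness. It also proves continuity, since the group action and the bounding graphs vary continuously on compact sets. ∎

### 3.2 Whitehead moves

Put $\phi(u)=\log(1+e^u)$ and
$$
D(u,v)=\int_u^v\phi(t)\,dt-\frac{u+v}2\bigl(\phi(v)-\phi(u)\bigr).
$$

**Lemma 3.2.** *There are signs $\sigma,\sigma'$, depending only on the orientation conventions, such that for every Whitehead move $\Delta\to\Delta'$ at an edge $e$,*
$$
U_{\Delta'}-U_\Delta=\sigma D(x_e,y_e),\qquad 2W_{\Delta'}-2W_\Delta=\sigma'D(x_e,y_e).
$$

*Proof.* The classical move [Ch] is the map $z\mapsto z+\sigma\phi(z_e)Je$ followed by a linear symplectic map. It adds $\sigma(z_e\,d\phi(z_e)-\phi(z_e)\,dz_e)$ to $\omega(dz,z)$, and it adds $\sigma(x_e\phi(y_e)-y_e\phi(x_e))$ to $\omega(y,x)$. Integration by parts gives the first formula.

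Modulo $\pi_1\Sigma$, the surfaces $P_\Delta$ and $P_{\Delta'}$ bound one ideal tetrahedron of the kind introduced in [Da]. The sign of $y_e-x_e$ decides on which side of $P_\Delta$ it lies. Exchanging $x$ and $y$ reverses this side and the sign of $D$, so we may assume $u=x_e<v=y_e$. The dihedral angles are $\alpha$, $\beta$ and $\alpha+\beta$, where
$$
2\alpha=\phi(v)-\phi(u),\qquad 2(\alpha+\beta)=v-u .
$$
By the formula of Meusburger and Scarinci [MS], the volume is
$$
\Lambda(\alpha)+\Lambda(\beta)-\Lambda(\alpha+\beta),\qquad \Lambda(t)=-\int_0^t\log|2\sinh \tau|\,d\tau .
$$
We have
$$
\frac{\sinh\alpha}{\sinh(\alpha+\beta)}=e^{(u+v-\phi(u)-\phi(v))/2},\qquad
\frac{\sinh\beta}{\sinh(\alpha+\beta)}=e^{-(\phi(u)+\phi(v))/2}.
$$
The differential of twice the volume is therefore $(\phi(u)+\phi(v))\,d(\alpha+\beta)-(u+v)\,d\alpha$, which equals $dD$. Both functions vanish at $u=v$. ∎

### 3.3 The volume formula

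**Proposition 3.3.** *$U_\Delta=2W_\Delta$.*

*Proof.* By continuity we may assume $\lambda=\tau\gamma$, where $\gamma$ is a simple closed curve with a puncture in each complementary component. Such laminations are dense in $\mathcal{ML}$. By Lemma 3.2, the number $U_\Delta-2\sigma\sigma'W_\Delta$ is independent of $\Delta$.

Choose a triangulation in which $\gamma$ is the core of an annulus made of two triangles. Let $\Delta_n$ be its image under $n$ Dehn twists along $\gamma$. As $n\to\infty$, the two triangles converge to ideal triangles that spiral to $\gamma$ and fill the two halves of the annulus. These limits, and all other triangles of $\Delta_n$, lie in faces of the boundary component bent along $\gamma$. Hence the Lipschitz graphs $P_{\Delta_n}$ converge to that component, and $W_{\Delta_n}\to0$ by Lemma 3.1.

Let $a,b$ be the edges of $\Delta_n$ crossing $\gamma$. With suitable labels,
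$$
2\cosh H_\gamma=2\cosh p+e^{w},\qquad p=\frac{x_a+x_b}2,\quad w=\frac{x_a-x_b}2 .
$$
In Penner's lambda lengths, $e^w$ is the product over the two boundary edges of the annulus divided by the product over $a$ and $b$. So $w\to-\infty$ uniformly along the earthquake path. Also,
$$
\partial_pH_\gamma=\frac{\sinh p}{\sinh H_\gamma},\qquad \partial_wH_\gamma=\frac{e^w}{2\sinh H_\gamma},\qquad |\dot w|=\tau|\partial_pH_\gamma|\le\tau .
$$
Thus $|p|\to H_\gamma$, the sign of $p$ is eventually constant along the path, and the oscillation of $w$ is bounded. Formula (3.1) gives $U_{\Delta_n}\to0$.

We conclude that $U_\Delta=2\sigma\sigma'W_\Delta$. To find the sign, fix $n$ with $w<0$ at $x$ and let $\tau\to0$. Then
$$
U_{\Delta_n}/\tau\to H_\gamma-p\,\partial_pH_\gamma-w\,\partial_wH_\gamma>0 .
$$
Since $W_{\Delta_n}\ge0$, we have $\sigma\sigma'=1$. ∎

Inversion in $PSL(2,\mathbb R)$ exchanges $x$ with $y$ and exchanges the two boundary components. We can therefore apply the proposition on both sides of $P_\Delta$. The terms $\omega(y,x)$ and $\omega(x,y)$ cancel in the sum.

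**Corollary 3.4.** *Let $(x,y)\in\mathcal F(\lambda,\mu)$, and let $z:[0,2]\to V$ be the closed path made of the two earthquakes. Put $H_t=H_\lambda$ for $t<1$ and $H_t=H_\mu$ for $t>1$. Then*
$$
2\operatorname{Vol}C(x,y)=\int_0^2\Bigl(H_t(z)-\frac12\langle dH_t(z),z\rangle\Bigr)dt. \tag{3.2}
$$

## 4 Geodesic functions of large multicurves

Throughout this section $h\to0^+$, and $C$ denotes constants independent of $h$.

### 4.1 Comparison with a power

We call a family of Laurent polynomials with nonnegative coefficients *small* if its exponents are $o(1/h)$ and the sum of its coefficients is at most $e^{o(1/h)}$. Products of small families are small.

By (2.1), $\Theta_\delta$ is at most $e^{Ch|\delta|^2}$ times a product of $|\delta|_1$ factors $\Theta_{\pm e}$. Its exponents are therefore at most $C|\delta|$, and its coefficients add up to at most $e^{C|\delta|+Ch|\delta|^2}$. So $\Theta_\delta$ is small when $\delta=o(1/h)$.

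Suppose that $F\le E*F'$, where $E$ is small and $F'\geq0$ has exponents $O(1/h)$. Then
$$
F[k]\le e^{o(1/h)}\max_{|k'-k|=o(1/h)}F'[k']. \tag{4.1}
$$

Let $a_h$ be the coordinate vector of $\lambda_h$. Choose simple closed curves $\gamma_j$, even integers $M_j$ and positive numbers $t_j\to0$ with $t_jM_j\gamma_j\to\lambda$. Let $b$ be the coordinate vector of $M_j\gamma_j$, and put $K=\lfloor t_j/h\rfloor$. We let $j=j(h)$ tend to infinity so slowly that $K\to\infty$ and $h\deg_q\Theta_b\to0$. Then
$$
hK\to0,\qquad b=o(1/h),\qquad a_h-Kb=o(1/h).
$$

**Lemma 4.1.** *Each of $\Theta_{a_h}$ and $\Theta_b^{*K}$ is bounded by a small family times the other.*

*Proof.* By (2.1), this holds for the pair $\Theta_{a_h}$, $\Theta_{Kb}$, and also $\Theta_{Kb}\le\Theta_b^{*K}$. It remains to bound $\Theta_b^{*K}$ by $\Theta_{Kb}=T_K(\Theta_b)$.

The classical trace formula and Proposition 2.1 give $\Theta_b=\mathbf e^b+\mathbf e^{-b}+R$, with $R\ge\mathbf e^{l}$ for some $l$. Define $S_0=1$, $S_1=\Theta_b$ and $S_{n+1}=\Theta_b*S_n-S_{n-1}$. If $S_n\ge\mathbf e^{\pm b}*S_{n-1}\ge0$ for both signs, then
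$$
S_{n+1}\ge(\mathbf e^{\pm b}+R)*S_n
$$
for both signs. By induction these inequalities hold for all $n$. Averaging them gives $S_{n+1}\ge\frac12\Theta_b*S_n$. Therefore
$$
T_K(\Theta_b)=\Theta_b*S_{K-1}-2S_{K-2}\ \ge\ R*S_{K-1}\ \ge\ 2^{-K}\,\mathbf e^l*\Theta_b^{*(K-1)} .
$$
The family $2^K\Theta_b*\mathbf e^{-l}$ is small, since $hK\to0$. ∎

### 4.2 Growth of the coefficients

Let $H_\lambda^*$ be the Legendre transform of $H_\lambda$. It is bounded below and equals $+\infty$ outside a bounded set. For a Lipschitz path $\kappa:[0,1]\to V^*$ with $\kappa(0)=0$, put
$$
\Phi_\lambda(\kappa)=\int_0^1\Bigl(\frac12\varepsilon(\kappa,\dot\kappa)-H_\lambda^*(\dot\kappa)\Bigr)dt,\qquad I_\lambda(p)=\sup_{\kappa(1)=p}\Phi_\lambda(\kappa).
$$
We call the first term the *area*. On a set of uniformly Lipschitz paths, the area is continuous in the uniform topology, and $\Phi_\lambda$ is upper semicontinuous.

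**Proposition 4.2.**

*(a) If $hk_h\to p$, then $\limsup h\log\Theta_{\lambda_h}[k_h]\le I_\lambda(p)$.*

*(b) Let $z:[0,1]\to V$ be smooth and $\kappa(t)=\int_0^tdH_\lambda(z)$. Then there are $k_h$ with $hk_h\to\kappa(1)$ and $\liminf h\log\Theta_{\lambda_h}[k_h]\ge\Phi_\lambda(\kappa)$.*

*Proof.* By Lemma 4.1 and (4.1), we may replace $\Theta_{\lambda_h}$ by $\Theta_b^{*K}$. Write $\Theta_b|_{h=0}=\sum c_k\mathbf e^k$. The convex functions
$$
\tilde H_h=hK\log\sum_k c_k\mathbf e^k=hK\log\bigl(2\cosh(M_j\ell_{\gamma_j}/2)\bigr)
$$
converge to $H_\lambda$. Hence they and their differentials converge locally uniformly.

Expand $\Theta_b^{*K}$ as a sum over words $w=(k_1,\dots,k_K)$. Let $\kappa_w$ be the piecewise linear path with $\kappa_w(i/K)=h(k_1+\dots+k_i)$. These paths are uniformly Lipschitz. The word $w$ contributes to the exponent $\kappa_w(1)/h$, with weight
$$
c_{k_1}\cdots c_{k_K}\,\exp\frac{\operatorname{area}(\kappa_w)+o(1)}h .
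$$
For a smooth path $z$, choose the letters independently, with $k_i=k$ having probability proportional to $c_ke^{\langle k,z(i/K)\rangle}$. If $\mathbb P_z$ is this law, the weight of $w$ equals
$$
\mathbb P_z(w)\exp\frac1h\Bigl(\operatorname{area}(\kappa_w)+\int_0^1\bigl(H_\lambda(z)-\langle\dot\kappa_w,z\rangle\bigr)dt+o(1)\Bigr), \tag{4.2}
$$
uniformly in $w$.

For (a), fix a real number $B>I_\lambda(p)$ and a Lipschitz path $\kappa$ ending at $p$. We have
$$
\inf_z\int\bigl(H_\lambda(z)-\langle\dot\kappa,z\rangle\bigr)dt=-\int H_\lambda^*(\dot\kappa)\,dt .
$$
With a suitable $z$, formula (4.2) shows that the words whose paths lie in some neighborhood of $\kappa$ have total weight at most $e^{B/h}$ for small $h$. By compactness, finitely many such neighborhoods contain all paths $\kappa_w$ ending near $p$.

For (b), the vector $hKk_i$ is bounded and has mean $d\tilde H_h(z(i/K))$ under $\mathbb P_z$. By the law of large numbers, $\kappa_w\to\kappa$ in probability. Also $H_\lambda(z)-\langle\dot\kappa,z\rangle=-H^*_\lambda(\dot\kappa)$. So the words whose paths lie within $o(1)$ of $\kappa$ have total weight $e^{(\Phi_\lambda(\kappa)+o(1))/h}$. The number of possible endpoints is polynomial in $1/h$, so one endpoint has the required weight. ∎

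### 4.3 The variational problem

Put $\Psi(d)=\sup_p\bigl(I_\lambda(p)+I_\mu(d-p)\bigr)$.

**Lemma 4.3.** *If $\lambda,\mu$ fill, then $\mathcal F(\lambda,\mu)\ne\emptyset$ and*
$$
\Psi(0)=2\max_{\mathcal F(\lambda,\mu)}\operatorname{Vol}C(x,y),\qquad \Psi(d)\le\Psi(0)+C|d| .
$$

*Proof.* We record a pair of paths by its velocity $v:[0,2]\to V^*$. Then $\Psi(d)$ is the supremum of
$$
Q(v)-\int_0^2 H_t^*(v)\,dt\qquad\text{subject to }\int_0^2 v\,dt=d,
$$
where the quadratic form $Q$ is the sum of the two areas.

The function $H_\lambda+H_\mu$ is convex and proper, so its Legendre transform is bounded on some ball $|d|\le\rho$. Hence each such $d$ is attained by a velocity with $\int H_t^*(v)\le C$. In particular $\Psi(0)$ is finite, and by semicontinuity it is attained.

Given an admissible $v$ with integral $d\ne0$, mix it with one of these velocities having integral $-\rho d/|d|$, giving the latter weight $|d|/(\rho+|d|)$. The mixture has integral $0$. The form $Q$ changes by $O(|d|)$, and by convexity $\int H_t^*$ increases by at most $O(|d|)$. This proves the inequality.

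Now let $v$ be a maximizer for $d=0$, and put $\kappa(t)=\int_0^tv$. Under this constraint, $Q$ is the area of the closed path $\kappa$, and its first variation is $\int\langle\delta v,J\kappa\rangle$. So $v$ also maximizes the concave functional
$$
u\mapsto\int_0^2\bigl(\langle u,J\kappa\rangle-H^*_t(u)\bigr)dt\qquad\text{subject to }\int_0^2 u\,dt=0 .
$$
The optimal value under the constraint $\int u=d$ is concave in $d$ and finite near $0$. It therefore has a supergradient $-x$ at $0$, and $v$ maximizes $\int(\langle u,x+J\kappa\rangle-H_t^*(u))\,dt$ with no constraint. This means that
$$
v=dH_t(z),\qquad z=x+J\kappa .
$$
Thus $z$ is a closed path made of two earthquakes. Conversely, every such path gives an admissible velocity $v=dH_t(z)$, since $J$ is invertible.

For any such path, $H_t^*(v)=\langle v,z\rangle-H_t(z)$ and $Q(v)=\frac12\int\langle v,z\rangle$. The value of the functional is the right-hand side of (3.2). ∎

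### 4.4 The constant term

Proposition 4.2 gives large coefficients whose exponents cancel only up to $o(1/h)$. We make them cancel exactly by using (2.2), which requires a suitable triangulation.

**Lemma 4.4.** *For two distinct points $x,y$ of Teichmüller space, there is a triangulation without self-folded triangles such that $x_e\ne y_e$ for every edge $e$.*

*Proof.* Start with a triangulation in which all punctures have valence at least three. Then no row of $\varepsilon$ vanishes, so no coordinate vanishes identically on $V$. The foliation-shear coordinates $\zeta_e$ identify $\mathcal{ML}$ with $V$ [Ch]. Hence the laminations with all $\zeta_e\ne0$ form an open dense set. The laminations with different lengths at $x$ and $y$ form a nonempty open set. Choose a simple closed curve $\gamma$ in both.

After $n$ Dehn twists along $\gamma$, the truncated length of an edge $f$ is $n\,i(f,\gamma)\ell_\gamma+O(1)$. A shear coordinate is half the alternating sum of four such lengths. So in the twisted triangulation
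$$
y_e-x_e=\pm n\,\zeta_e(\gamma)\bigl(\ell_\gamma(y)-\ell_\gamma(x)\bigr)+O(1),
$$
which is nonzero for large $n$. ∎

*Proof of Theorem 2.2.* The sum defining the pairing has polynomially many terms. Proposition 4.2(a) and compactness give
$$
\limsup h\log\langle\lambda_h,\mu_h\rangle_h\le\Psi(0).
$$

For the lower bound, take $(x,y)\in\mathcal F(\lambda,\mu)$ of largest volume. A nontrivial earthquake has no fixed point, so $x\ne y$. The pairing and, by Lemma 4.3, the number $\Psi(0)$ do not depend on $\Delta$. We may therefore use the triangulation of Lemma 4.4. Put $p=J^{-1}(y-x)$, so that $|\varepsilon(e,p)|=|y_e-x_e|>0$ for all $e$.

Proposition 4.2(b), applied to the two earthquakes, gives $k_h,l_h\in L$ with
$$
hk_h\to p,\qquad hl_h\to-p,\qquad h\log\bigl(\Theta_{\lambda_h}[k_h]\,\Theta_{\mu_h}[l_h]\bigr)\ge\Psi(0)-o(1). \tag{4.3}
$$
We claim that, for any edge $e$ and any integers $d_h=o(1/h)$, we can add $d_he$ to one of $k_h,l_h$ and retain (4.3).

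The numbers $\varepsilon(e,k_h)$ and $\varepsilon(e,l_h)$ have opposite signs, so one of the two exponents is $e$-divisible. Say it is $k_h$. In (2.2) we have $hm\to M=|y_e-x_e|>0$. Let $j_h$ index the largest term. Uniformly in $j$,
$$
h\log{m\brack j}=g(Mj/m)+o(1),\qquad g(u)=\int_0^u\log\frac{\sinh((M-t)/2)}{\sinh(t/2)}\,dt .
$$
The function $g$ is continuous on $[0,M]$, satisfies $g(M-u)=g(u)$, and has $g(\delta)/\delta\to\infty$ as $\delta\to0^+$.

Suppose that $hj_h\to0$ along a subsequence. Add $\lfloor\delta/h\rfloor$ to $j_h$ and $\lfloor\delta/h\rfloor e$ to $k_h$. The factor $c_{k_h-j_he}$ is unchanged, and the binomial gains $e^{(g(\delta)+o(1))/h}$. Proposition 4.2(a) and Lemma 4.3 then give
$$
\Psi(0)+g(\delta)\le\Psi(\delta e)\le\Psi(0)+C\delta ,
$$
which is false for small $\delta$. The case $hj_h\to M$ is excluded in the same way.

So $0\le j_h+d_h\le m$ for small $h$. Replacing $j_h$ by $j_h+d_h$ changes the binomial by a factor $e^{o(1/h)}$, which proves the claim.

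Finally, $k_h+l_h$ is an integer combination of edges with coefficients $o(1/h)$. Applying the claim once for each edge, we obtain (4.3) with $k_h+l_h=0$. This is one of the nonnegative terms of $\langle\lambda_h,\mu_h\rangle_h$. ∎

## 5 Continuation to hyperbolic geometry

Let $\lambda,\mu$ be as in Theorem 2.3, and let $h=s/N$ be complex. Put $f=H_\lambda+H_\mu$ and let $x^0$ be its minimum point. The Hessian of $f$ at $x^0$ is positive definite, by Wolpert's strict convexity of length functions [Wo]. We write
$$
Z_N(x)=(\Theta_{N\lambda}*\Theta_{N\mu})(x),\qquad x\in V\otimes\mathbb C .
$$

### 5.1 Absence of zeros

The polynomial $T_n(G)$ is a sum over the matchings of a path with $n$ sites. An unmatched site has weight $G$. A matched edge has weight $-1$, except that the first edge has weight $-2$.

Accordingly, we assign a path to each component of $N\lambda$ and $N\mu$. We number all the sites $1,\dots,n$ consecutively, so that $n$ is proportional to $N$. The site $j$ carries a geodesic function $G_j=\sum_kc_{j,k}\mathbf e^k$.

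For a set $U$ of sites and vectors $x_j\in V\otimes\mathbb C$, define $Z_U$ as the sum, over all matchings within $U$, of the edge weights times
$$
\sum_{(k_j)}\ \prod_jc_{j,k_j}e^{\langle k_j,x_j\rangle}\ \prod_{i<j}q^{\varepsilon(k_i,k_j)},
$$
where $i,j$ run over the unmatched sites of $U$. If $U$ contains all the sites and all $x_j=x$, this is $Z_N(x)$.

**Lemma 5.1.** *There are $\eta,r>0$ such that $Z_N(x)\ne0$ for $|x-x^0|<\eta$, $|s|<r$ and all $N$.*

*Proof.* Choose $\delta>0$ with $G_j(x^0)|_{h=0}\ge2+2\delta$ for all $j$. We prove by induction on $|U|$ that, on the domain $|x_i-x^0|<\eta(2-|U|/n)$, the following hold for all $j\in U$.

1. $Z_U\ne0$ and $|\partial_{x_j}\log Z_U|\le C_1$.
2. $|Z_U|\ge2|Z_{U-j}|$ if $j$ has no neighbor in $U$.
3. $|Z_U|\ge|Z_{U-j}|$ if $j$ has one neighbor in $U$ and is not the first site of a path.

Expanding at $j$ gives
$$
Z_U=\sum_kc_{j,k}e^{\langle k,x_j\rangle}Z_{U-j}\bigl(x_i\pm\tfrac h2Jk\bigr)-\sum_{j'}w_{jj'}Z_{U-j-j'} .
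$$
The sign is that of $i-j$. The site $j'$ runs over the neighbors of $j$ in $U$, and $w_{jj'}\in\{1,2\}$.

For small $r$, the shifted vectors lie in the domain for $U-j$. By (1), the shift multiplies $Z_{U-j}$ by $1+O(C_1r)$. The first sum divided by $Z_{U-j}$ is therefore $G_j(x^0)|_{h=0}+O(\eta+C_1r)$. Its modulus is at least $2+\delta$ if $\eta$ and $C_1r$ are small.

By (2) and (3) for $U-j$, each term of the second sum has modulus at most $|Z_{U-j}|$. The exception is when $j$ is a first site, and then there is at most one term, of modulus at most $2|Z_{U-j}|$. This gives (2), (3) and $|Z_U|\ge\delta|Z_{U-j}|$.

Differentiating the expansion gives $|\partial_{x_j}Z_U|\le C|Z_{U-j}|$, with $C$ independent of $C_1$ once $C_1r$ is small. We take $C_1=C/\delta$ and then choose $r$. ∎

**Lemma 5.2.** *For small $r$ and large $N$, the constant term of $Z_N$ is nonzero when $|s|<r$.*

*Proof.* Let $L_0$ be the lattice spanned by the differences of exponents within each $G_j$. Each $G_j$ contains two opposite exponents $\pm a_j$, and the weights are even, so all exponents of $Z_N$ lie in $L_0$. This lattice has full rank because $f$ is proper. The constant term is the average of $Z_N(x^0+iy)$ over the torus $V/2\pi L_0^*$.

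Fix a small ball $B$ about $y=0$ on which $\operatorname{Re}f(x^0+iy)\le f(x^0)-c|y|^2$, with $c>0$.

*Outside $B$.* At $h=0$, write $G_j=\mathbf e^{a_j}+\mathbf e^{-a_j}+R_j$. This is the trace of the matrix
$$
\begin{pmatrix}\mathbf e^{a_j}+R_j&R_j\\ \mathbf e^{-a_j}&\mathbf e^{-a_j}\end{pmatrix},
$$
which has determinant $1$ and is positive at $x^0$. By the equality case of the Perron–Frobenius theorem, its spectral radius at $x^0+iy$ is smaller than at $x^0$, unless all monomials of $G_j$ have the same phase. For $y\notin B$, the radius is therefore smaller for some $j$, with a uniform gap. This gap survives the $O(1/N)$ dependence of the coefficients on $h$.

Expand $\exp\bigl(\frac h2\sum_{i<j}\varepsilon(k_i,k_j)\bigr)$ as a power series. The term of order $m$ consists of at most $n^{2m}$ summands, each marking at most $2m$ unmatched sites. The intervals between the marked sites contribute Chebyshev polynomials in the numbers $G_j(x^0+iy)$. Each summand is therefore at most $\frac{|h|^m}{m!}C^{m+1}e^{N(f(x^0)-c')}$, with $c'>0$. Summing, we get
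$$
|Z_N(x^0+iy)|\le Ce^{N(f(x^0)-c'+C|s|)},\qquad y\notin B. \tag{5.1}
$$

*Inside $B$.* By Lemma 5.1, the functions $f_N=\frac1N\log Z_N$ are holomorphic in $(x,s)$. Their real parts are uniformly bounded above, and they converge to $f$ for real $x$ and $s=0$. Hence, on a smaller domain, $f_N=f+O(|s|)+o(1)$, together with derivatives in $x$. So $f_N$ has a nondegenerate critical point $x_N=x^0+O(|s|)+o(1)$.

Translate the contour $x^0+iB$ to $x_N+iB$. The boundary error satisfies a bound of the form (5.1). By Laplace's method, the translated integral has modulus at least
$$
cN^{-\dim V/2}e^{N(f(x^0)-C|s|-o(1))}.
$$
For small $r$, this dominates both errors. ∎

### 5.2 Identification of the limit

*Proof of Theorem 2.3.* By Lemma 5.2, the functions $\frac1N\log\langle N\lambda,N\mu\rangle_{s/N}$ are holomorphic for $|s|<r$. We take the branch that is real at $0$. Their real parts are uniformly bounded above, and they converge for $s>0$ by Theorem 2.2. By Vitali's theorem they converge to a holomorphic function $F$.

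Divide the equation $E_{s\mu}E_{s\lambda}x-x=0$ by $s$. At $s=0$ it becomes $J\,df=0$. By the implicit function theorem it has a unique holomorphic solution $x(s)$ near $x^0$. This construction is the one used for almost Fuchsian groups in [Bo2].

For small $s>0$ there is no other real solution. Indeed, a closed path $z$ through $x$ has diameter $O(s)$ and satisfies $\int dH_t(z)\,dt=0$, with $H_t$ formed from $\lambda,\mu$. Integrating the inequality
$$
H_t(x^0)\ge H_t(z)+\langle dH_t(z),x^0-z\rangle
$$
gives $f(x)\le f(x^0)+O(s)$, so $x$ is close to $x^0$.

By Theorem 2.2 and (3.2), $sF(s)$ is thus the value of $\int(sH_t(z)-\frac12\omega(\dot z,z))\,dt$ on the closed path through $x(s)$. This functional is stationary on that path, so
$$
\frac d{ds}\bigl(sF(s)\bigr)=f(x(s)). \tag{5.2}
$$
By analyticity, (5.2) holds for all small complex $s$.

The point $E_{s\lambda}x(s)$ solves the equation for $-s$, so it equals $x(-s)$. For $s=i\theta$ this is the complex conjugate of $x(s)$. Consequently the points
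$$
m_+=E_{i\theta\lambda/2}\,x(i\theta),\qquad m_-=E_{-i\theta\mu/2}\,x(i\theta)
$$
are real. An imaginary earthquake is a bending. So the quasi-Fuchsian group $x(i\theta)$ is obtained by bending $m_+$ along $\theta\lambda/2$, and also by bending $m_-$ along $\theta\mu/2$ in the opposite direction. For small $\theta$, these bent surfaces are the two boundary components of its convex core $C_\theta$ [Bo2].

Bonahon's Schläfli formula [Bo1] says that the derivative of the volume is half the length of the derivative of the bending measure. Here it gives
$$
\frac d{d\theta}\operatorname{Vol}C_\theta=\frac{\ell_\lambda+\ell_\mu}4=\frac12f(x(i\theta)).
$$
The volume vanishes at $\theta=0$. Comparing with (5.2), we obtain $\theta F(i\theta)=2\operatorname{Vol}C_\theta$. ∎

**Example 5.3.** Let $\alpha,\beta$ be curves meeting once on the punctured torus, and let $N$ run through the even integers. By symmetry, the two curves have the same length $\ell$ at $x(s)$, and the torus at the midpoint of the first earthquake is rectangular. The twist formula gives $\sinh(\ell/2)=\cosh(s/4)$. By (5.2), for small $s$,
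$$
\lim\frac1N\log\langle N\alpha,N\beta\rangle_{s/N}=\frac2s\int_0^s\operatorname{arcsinh}\bigl(\cosh(t/4)\bigr)\,dt .
$$

## 6 Conclusion

The product of two quantum geodesic functions determines the volume of a convex core, and the terms that dominate it follow Thurston's earthquakes. The proof for real $q$ rests on positivity and on the form of the Whitehead move, and needs no explicit formula for the coefficients.

The results have three limits.

- Theorem 2.2 contains a maximum over $\mathcal F(\lambda,\mu)$. Mess [Me] asked whether the bending laminations determine the manifold. We neither use nor prove this in general.
- The hyperbolic statement is proved only for multicurves with small bending. We expect it to hold for all bending angles less than $\pi$, but our method does not control the cancellations in that range.
- The surface must have a puncture, because the proof uses shear coordinates.

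## References

[AK] Allegretti D., Kim H.K., A duality map for quantum cluster varieties from surfaces, arXiv:1509.01567.

[AnK] Andersen J.E., Kashaev R., A TQFT from quantum Teichmüller theory, *Comm. Math. Phys.* **330** (2014).

[Ba] Barvinok A., *Combinatorics and complexity of partition functions*, Springer, 2016.

[BB] Benedetti R., Bonsante F., Canonical Wick rotations in 3-dimensional gravity, *Mem. Amer. Math. Soc.* **198** (2009).

[BDKY] Belletti G., Detcherry R., Kalfagianni E., Yang T., Growth of quantum 6j-symbols and applications to the volume conjecture, arXiv:1807.03327.

[Bo1] Bonahon F., A Schläfli-type formula for convex cores of hyperbolic 3-manifolds, *J. Differential Geom.* **50** (1998).

[Bo2] Bonahon F., Kleinian groups which are almost Fuchsian, *J. Reine Angew. Math.* **587** (2005).

[BSc] Bonsante F., Schlenker J.-M., Fixed points of compositions of earthquakes, arXiv:0812.3471.

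[BSe] Bonsante F., Seppi A., Anti-de Sitter geometry and Teichmüller theory, in *In the Tradition of Thurston*, Springer, 2020.

[BST] Bonsante F., Seppi A., Tamburelli A., On the volume of anti-de Sitter maximal globally hyperbolic three-manifolds, arXiv:1703.01068.

[BW] Bonahon F., Wong H., Quantum traces for representations of surface groups in $SL_2(\mathbb C)$, *Geom. Topol.* **15** (2011).

[BWY] Bonahon F., Wong H., Yang T., Asymptotics of quantum invariants of surface diffeomorphisms I, arXiv:2112.12852.

[CF] Chekhov L., Fock V., A quantum Teichmüller space, *Theoret. and Math. Phys.* **120** (1999).

[CGV] Costantino F., Guéritaud F., van der Veen R., On the volume conjecture for polyhedra, arXiv:1403.2347.

[Ch] Chekhov L., Teichmüller theory of bordered surfaces, *SIGMA* **3** (2007), 066.

[CKKO] Cho S.Y., Kim H., Kim H.K., Oh D., Laurent positivity of quantized canonical bases for quantum cluster varieties from surfaces, *Comm. Math. Phys.* **373** (2020).

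[CP] Chekhov L., Penner R., On quantizing Teichmüller and Thurston theories, in *Handbook of Teichmüller Theory*, Vol. I, EMS, 2007.

[Da] Danciger J., Ideal triangulations and geometric transitions, *J. Topol.* **7** (2014).

[DZ] Dembo A., Zeitouni O., *Large deviations techniques and applications*, Springer, 1998.

[FG] Fock V., Goncharov A., Moduli spaces of local systems and higher Teichmüller theory, *Publ. Math. IHÉS* **103** (2006).

[Ka1] Kashaev R., The hyperbolic volume of knots from the quantum dilogarithm, *Lett. Math. Phys.* **39** (1997).

[Ka2] Kashaev R., Quantization of Teichmüller spaces and the quantum dilogarithm, *Lett. Math. Phys.* **43** (1998).

[Ke] Kerckhoff S., Earthquakes are analytic, *Comment. Math. Helv.* **60** (1985); Lines of minima in Teichmüller space, *Duke Math. J.* **65** (1992).

[LMSWY] Liu T., Ming S., Sun X., Wu B., Yang T., $U_{q\tilde q}\mathfrak{sl}(2;\mathbb R)$ Turaev–Viro invariants for cusped 3-manifolds, arXiv:2608.16560.

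[Me] Mess G., Lorentz spacetimes of constant curvature, *Geom. Dedicata* **126** (2007).

[MQ] Mandel T., Qin F., Bracelets bases are theta bases, arXiv:2301.11101.

[MS] Meusburger C., Scarinci C., Lightlike and ideal tetrahedra, arXiv:1909.00932.

[Wo] Wolpert S., On the symplectic geometry of deformations of a hyperbolic surface, *Ann. of Math.* **117** (1983); Geodesic length functions and the Nielsen problem, *J. Differential Geom.* **25** (1987).
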